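# A Noether–Lefschetz theorem over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $\epsilon>0$ and a sufficiently large odd prime power $q$. We prove that, as $d\to\infty$, a proportion at least $\frac12-\epsilon$ of the smooth degree $d$ surfaces in $\mathbb P^3_{\mathbb F_q}$ have Picard group generated by the hyperplane class and satisfy the Tate conjecture. A proportion at least $1-\epsilon$ have Picard number at most $2$. The main input is a vanishing theorem for the twisted cohomology of discriminant complements, in a range proportional to their dimension. We combine it with a Cayley–Bacharach theorem that controls the error terms in point counts.

## 1 Introduction

Let $V_d$ be the space of degree $d$ forms in $x_0,\dots,x_3$. Write $X_f\subset\mathbb P^3$ for the surface $f=0$, and let $U\subset V_d$ be the discriminant complement. Poonen [Po] found the density of $U(\mathbb F_q)$ as $d\to\infty$. Vakil–Wood [VW] proved the motivic analogue, and Banerjee [Ba] studied its error term by means of Cayley–Bacharach sets.

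We study what a typical member of $U(\mathbb F_q)$ looks like. Our contributions are the following.

1. A Noether–Lefschetz theorem with $q$ fixed and large (Theorem 1.1).
2. The Katz–Sarnak one-level density, with no restriction on the support, when first $d$ and then $q$ tend to infinity (Theorem 1.2).
3. Vanishing of twisted cohomology in a range of order $d^3$ (Theorem 1.3).

### 1.1 Zeta functions of surfaces

The characteristic is always odd, and $\ell\in\{3,5\}$ is different from it. The groups $H^2_{\rm prim}(X_f,\mathbb Q_\ell(1))$ form an orthogonal local system $\mathcal V$ on $U$, of weight $0$ and rank $b=b_d=d^3-4d^2+6d-3$. For $f\in U(\mathbb F_q)$, let $e^{i\theta_1},\dots,e^{i\theta_b}$ be the Frobenius eigenvalues. Define
$$L_f(u)=\prod_j(1-ue^{i\theta_j})=\sum_c(-1)^cE_cu^c,\qquad \frac1{L_f(u)}=\sum_aS_au^a,\qquad p_k=\sum_je^{ik\theta_j}.$$
Then
$$\#X_f(\mathbb F_{q^k})=1+q^k+q^{2k}+q^kp_k. \tag{1.1}$$
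Let $m(f)$ be the multiplicity of the eigenvalue $1$. The Picard number of $X_f$ over $\mathbb F_q$ is at most $1+m(f)$, and the Tate conjecture asserts equality. The sign of the functional equation is $(-1)^{m(f)}=(-1)^bE_b$.

**A note on constants.** $\Pr$ and $\mathbb E$ refer to a uniformly random $f\in V_d(\mathbb F_q)$. Constants $C$ may depend on fixed parameters, but never on $q$ or $d$. In Sections 5 and 6, $q$ is large in terms of the fixed parameters, and $d$ is large in terms of these and $q$.

### 1.2 Statement of results

**Theorem 1.1.** *For every $\epsilon>0$ there is $q_0$ with the following property. If $q\ge q_0$ is odd and $d$ is sufficiently large, then each of the conditions $m(f)=0$ and $m(f)=1$ holds for a proportion at least $\frac12-\epsilon$ of $U(\mathbb F_q)$.*

If $m(f)=0$, then $X_f$ satisfies the Tate conjecture. Its Brauer group is therefore finite [Mi], and $\operatorname{Pic}X_f=\mathbb Z\cdot\mathcal O(1)$ by [SGA7, XI, 1.8]. If $m(f)=1$, the Picard number is at most $2$. Under the Tate conjecture it equals $2$, so the constant $\frac12$ is then optimal.

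**Theorem 1.2.** *Let $\phi$ be an even Schwartz function whose Fourier transform has compact support. Put $D_\phi(f)=\sum_j\sum_{n\in\mathbb Z}\phi\big(b(\frac{\theta_j}{2\pi}+n)\big)$. Then*
$$\lim_{q\to\infty,\ q\text{ odd}}\ \limsup_{d\to\infty}\ \Big|\frac1{\#U(\mathbb F_q)}\sum_{f\in U(\mathbb F_q)}D_\phi(f)-\hat\phi(0)-\tfrac12\phi(0)\Big|=0.$$

Call $\mathcal T=f_0+G\,V_{d-\gamma}$ an *admissible coset of level $\gamma$* if $G\ne0$ is a form of degree $\gamma$ divisible by $x_0$, and $f_0|_{x_0=0}$ defines a smooth plane curve. Every $f\in\mathcal T$ then has finitely many singular points, all with $x_0\neq0$.

**Theorem 1.3.** *Given $\alpha,\sigma>0$, there are $\epsilon,C>0$ such that the following holds for large $d$, over the algebraic closure of any finite field of odd characteristic. Let $\mathcal T$ be admissible of level at most $\epsilon d$. Let $W=\wedge^c\mathcal V\otimes\operatorname{Sym}^a\mathcal V$ with $c\ge\alpha d^3$ and $a\le\sigma d^3$. Then*
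$$H^i(\mathcal T\cap U,W)=0\quad\text{for } i\le\epsilon d^3,\qquad \sum_i\dim H^i(\mathcal T\cap U,W)\le C^{d^3}.$$

If $\mathcal T$ is defined over $\mathbb F_q$, then duality, the trace formula and [De] give
$$\Big|\sum_{f\in(\mathcal T\cap U)(\mathbb F_q)}E_cS_a\Big|\le C^{d^3}q^{-\epsilon d^3/2}\,\#\mathcal T(\mathbb F_q). \tag{1.2}$$

*Remark.* The error in Theorem 1.1 is only shown to tend to $0$ as $q$ grows. We prove nothing about small or even $q$, or about the Picard number over $\overline{\mathbb F}_q$.

### 1.3 Motivation and earlier work

#### 1.3.1 Homological stability

Tommasi [To], Aumonier [Au] and Das–Howe [DH] proved stability for discriminant complements in a range linear in $d$. Banerjee [Ba] asks what happens beyond that range and what it implies for point counts. The Betti bounds available here are exponential in $d^3$, so a linear range cannot overcome them. Theorem 1.3 gives a range of the right order.

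Twisted homological stability has been used to average $L$-functions in [EVW, BDPW, MPPR, EL]; see also [Sa]. Those stability theorems concern braid groups. We instead restrict to a complete family of reducible surfaces with one large fixed component, and use the monodromy of that component.

#### 1.3.2 Arithmetic statistics

For fixed $d\geq4$ and $q\to\infty$, the statistics of $L_f$ follow from Deligne's equidistribution theorem [KS]. That argument needs $q$ to be large in terms of $d$. For fixed $q$, Poonen's sieve describes any fixed number of the traces $p_k$; see [Po, Ho]. The multiplicity $m(f)$, however, involves traces with $k$ larger than any fixed multiple of $b$. The closest analogue of Theorem 1.1 that we know in this order of limits concerns quadratic twist families [EL].

We borrow the degeneration method of Wan–Zhang [WZ] in Lemma 3.1, and the variance argument of Poonen–Slavov [PS] in Proposition 5.1. Section 5 uses elementary symmetric functions in the spirit of [GY]. Section 6 adapts Soundararajan's method for bounding moments [So].

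### 1.4 Cayley–Bacharach sets

A *finite set* $Z\subset\mathbb P^3$ will mean a Galois-stable finite set of geometric points. We write $|Z|$ for their number and $h_Z$ for the Hilbert function. We say $Z$ is *independent in degree $n$* if $h_Z(n)=|Z|$. A nonempty $Z$ is *Cayley–Bacharach for $\mathcal O(n)$* if every degree $n$ form vanishing at all but one of its points vanishes on $Z$. We use three standard facts.

* A set that is dependent in degree $n$ contains a Cayley–Bacharach set for $\mathcal O(n)$, namely the support of a rational relation.
* The ideal of a set independent in degree $n$ is generated in degrees at most $n+1$. So if each $Z_i$ is independent in degree $n_i$, their union is independent in degree $\sum(n_i+1)$.
* A surface $W$ of degree $e\le x+1$ satisfies $e(x+1)^2/6\le h_W(x)\le e\binom{x+2}2$.

## 2 Dependent sets concentrate on surfaces or curves

The results of [Ba] concern sets of size $O(d)$. We need sets of size comparable to $d^3$.

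**Proposition 2.1.** *If $Z$ is Cayley–Bacharach for $\mathcal O(n)$ and $1\le x\le n$, then $|Z|\ge\frac n{4x}h_Z(x)$.*

*Proof.* Work over the algebraic closure. Let $R_y$ be the space of functions on $Z$ given by forms of degree $y$. Suppose $x+y\le n$, and take the finest partition $Z=\bigsqcup Z_i$ along which $R_{x+y}$ splits as a direct sum. By the Cayley–Bacharach property no part is a single point, so $h_{Z_i}(x)\ge2$.

Kneser's theorem for coordinatewise products [MZ, Theorem 3.3] states that $\dim RR'\ge\dim R+\dim R'-\dim\operatorname{Stab}(RR')$. On each part the stabilizer consists of scalars. Hence $h_{Z_i}(x+y)\ge h_{Z_i}(y)+\frac12h_{Z_i}(x)$. Summing gives $h_Z(x+y)\ge h_Z(y)+\frac12h_Z(x)$. Apply this $\lfloor n/x\rfloor$ times. ∎

For $0<\delta\le\delta_0:=10^{-4}$, put
$$t=\lfloor\delta^3d\rfloor,\qquad \tau=\delta^2d^2/6,\qquad \theta=\delta^9/10.$$
An $\mathbb F_q$-irreducible surface $W$ of degree $e\le t$ is *dense for $Z$* if $|Z\cap W|>\tau e$. A *cluster* is a finite set $Y$ lying on a complete intersection curve of type $(e_1,e_2)$, where $e_1\le e_2\le\delta d$ and $|Y|\ge de_1e_2/100$.

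There are at most $q^{7e_1e_2^2}$ complete intersection curves of type $(e_1,e_2)$. To see this, choose the first equation, and then the second modulo the first.

**Proposition 2.2.** *Let $d$ be large. Suppose $|Z|\le\theta d^3$, no surface is dense for $Z$, and $Z$ is dependent in degree $\lfloor d/3\rfloor$. Then $Z$ contains a cluster.*

*Proof.* Take a Cayley–Bacharach subset $Y$ for $\mathcal O(n)$, with $n=\lfloor d/3\rfloor$. A surface of least degree containing $Y$ has degree $e\le t$, since $|Y|<\dim V_t$.

Suppose that this surface is a sum $W+W'$ with $1\le\deg W\le e/2$. Then $Y\setminus W'$ is nonempty, lies on $W$, and is Cayley–Bacharach for $\mathcal O(n-\deg W')$. Replace $Y$ by this set and repeat. The total loss in $n$ is at most $2t$. So we may assume that $n\ge d/4$ and that the least-degree surface $W$ is irreducible, of degree $e_1\le t$.

Let $e_2\geq e_1$ be the least degree of a form that vanishes on $Y$ but not on $W$. Since $|Y|\le\tau e_1<h_W(\lfloor\delta d\rfloor)$, we have $e_2\le\delta d$. Also $h_Y(e_2)\ge h_W(e_2-1)\ge e_1e_2^2/6$. Proposition 2.1 now gives $|Y|\ge de_1e_2/96$. ∎

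## 3 Preparatory lemmas

In Sections 3 and 4 the ground field $\mathbb F$ is the algebraic closure of a finite field. We extend coefficients to $\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$ when needed. Besides the formalism of [BBD], we use the following results.

* **Monodromy** [KS, Theorem 11.4.9]. For $d\ge4$, the geometric monodromy group of $\mathcal V$ is the full orthogonal group.
* **Weak Lefschetz** [Ka1, Appendix]. For a perverse sheaf on a quasi-projective variety, restriction to a general hyperplane section is bijective on cohomology in degrees $<-1$ and injective in degree $-1$.
* **Exponential sums** [De, §3.7]. Consider polynomials on $\mathbb A^D$ of degree prime to the characteristic, with smooth leading form. The compactly supported cohomology of their Artin–Schreier sheaves lies in degree $D$, and is lisse in families.
* **Fourier transform** [KL]. The Fourier transform is $t$-exact, and its $!$ and $*$ versions agree. It therefore commutes with nearby cycles in a parameter.

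**Lemma 3.1.** *If $\mathcal T$ is admissible and $a\le\sigma d^3$, then $W=\wedge^c\mathcal V\otimes\operatorname{Sym}^a\mathcal V$ has total Betti number at most $C^{d^3}$ on $\mathcal T\cap U$.*

*Proof.* We may assume $c\le b$. Take a general flag of affine subspaces $\mathbb A^j\subset\mathcal T$, and put $Y_j=\mathbb A^j\cap U$. Let $\mathcal A$ be the complex on $\mathcal T$ with stalks $R\Gamma_c(X_f\cap\mathbb A^3)[2]$, and put $\mathcal G=\wedge^c\mathcal A\otimes\operatorname{Sym}^a\mathcal A$. Over $U$, the complex $\mathcal G$ has lisse cohomology in degrees $\ge0$. The self-dual sheaf $W$ is a quotient of $\widetilde W=\mathcal H^0\mathcal G$.

By weak Lefschetz and Artin vanishing, the cohomology of the pair $(Y_j,Y_{j-1})$ with lisse coefficients lies in degree $j$. It is thus exact in the coefficients, and
$$h^j(\mathcal T\cap U,W)\le h^j(Y_j,Y_{j-1};\widetilde W^\vee)\le h^j_c(Y_j,\mathcal G)+h_c^{j-1}(Y_{j-1},\mathcal G).$$

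Let $\mathcal S$ be the sheaf whose stalk at $f$ is the space of functions on $\operatorname{Sing}X_f$. The complex $\wedge^\bullet\mathcal S$ resolves the constant sheaf of $\mathcal T\cap U$ extended by zero. So it suffices to bound $H_c^{j-k}(\mathbb A^j,\wedge^k\mathcal S\otimes\mathcal G)$ for $k\le d^3$.

Detect the equations $f=0$ and $f=df=0$ by additive characters, with one multiplier for each equation. The group in question becomes an isotypic part of $H^D_c(\mathbb A^D,\mathcal L_\psi(\varphi))$, for a one-dimensional character of $\mathfrak S_k\times\mathfrak S_c\times\mathfrak S_a$. Here $D=j+7k+4(a+c)$. The phase $\varphi$ has degree at most $1$ in the coordinates $y$ of $\mathbb A^j$, at most $1$ in the multipliers $\lambda$, and at most $d$ in the space variables $x$.

Choose $n\in\{d,d+1\}$ prime to the characteristic, and put $\varphi_0=\sum y^4+\sum\lambda^4+\sum x^{4n}$. Substitute $y^n$ for $y$ and $\lambda^n$ for $\lambda$, apply Deligne's theorem, and take invariants under the roots of unity. This shows that for $v\ne0$ the cohomology of $v\varphi_0+\varphi$ is equivariantly isomorphic to that of $\varphi_0$. Up to a sign character, the latter is
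$$M_0\otimes M_1^{\otimes k}\otimes M_2^{\otimes(a+c)},\qquad \dim M_0=3^j,\quad \dim M_1,\dim M_2\le Cd^3.$$
The isotypic part is a product of $M_0$ with symmetric or exterior powers, so it has dimension at most $C^{d^3}$.

Finally, Artin vanishing shows that the sheaf $R^D\pi_!$ on the $v$-line has no sections with finite support. Its stalk at $v=0$ therefore embeds equivariantly in the generic stalk. ∎

**Lemma 3.2.** *Let $\mathcal T$ be admissible of level $\gamma\le d-2e-1$, and put $s=\dim V_e-1$. Every member of a general $s$-dimensional affine subspace of $\mathcal T$ has at most $(e+\gamma)d^2$ singular points.*

*Proof.* If $\operatorname{Sing}X_f$ lies on a surface of degree $e+\gamma$, the bound follows from Bézout's theorem. Otherwise it contains $s+1$ points outside $X_G$ that are independent in degree $e$. Their first-order neighbourhoods are independent in degree $2e+1$. Such $f$ form a set of codimension at least $4(s+1)-3(s+1)>s$, which a general subspace misses. ∎

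Let $B=V_{d'}$ with $d'$ large, and let $K=\mathbb F(B)$. Write $H$ for the representation of $\operatorname{Gal}(\overline K/K)$ on the primitive cohomology of the generic surface $X_F$.

An irreducible $\overline{\mathbb F}_\ell$-local system on a dense open subset of $B$ determines a simple perverse sheaf on $B$. Its *Fourier rank* is the dimension of the support of the Fourier transform of this sheaf. If the transform of a complex has support of dimension at most $\rho$, then by $t$-exactness every composition factor of its generic stalk has Fourier rank at most $\rho$.

**Lemma 3.3.** *Let $n\le d'^3/100$ and $c>n$. Every nonzero subrepresentation $R$ of $\wedge^cH\otimes\operatorname{Sym}^aH$ has a composition factor modulo $\ell$ of Fourier rank at least $n$.*

*Proof.* By the monodromy theorem, $R$ is stable under $O(H)$. View its elements as polynomial differential $c$-forms. Some element is nonzero at a unit vector. So in a suitable orthonormal basis it contains a monomial $x_1^a\,dx_I$, on which at least $c-1$ coordinate reflections act by $-1$. Project to that sign character and apply $O(H)$. We find that for any $n$ mutually orthogonal reflections, $R$ has a nonzero vector on which all of them act by $-1$.

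Choose points $P_1,\dots,P_n$ independent in degree $\lfloor(d'-3)/2\rfloor$, with ideal $I$. Then $I^2(d'-1)$ is globally generated. So a general $F_0\in H^0(I^2(d'))$ has nodes at the $P_i$ and is smooth elsewhere.

Near $F_0$ the discriminant has $n$ transverse branches, with equations $F(P_i)+O((F-F_0)^2)$. By the Picard–Lefschetz formula [SGA7, XV] and Abhyankar's lemma, the local monodromy is $\{\pm1\}^n$. It acts by mutually orthogonal reflections, through the square roots of these equations.

Pull back along $F=F_0+uF'$ and take nearby cycles at $u=0$. For $u\ne0$ this substitution is an affine automorphism of $B$, and nearby cycles do not increase dimensions of supports. So Fourier rank does not increase. Since $\ell$ is odd, the nearby cycles of some composition factor of $R$ modulo $\ell$ contain the quadratic Kummer sheaf of $\prod_iF'(P_i)$. The linear forms $F'(P_i)$ are independent, so this sheaf has Fourier rank $n$. ∎

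## 4 Proof of Theorem 1.3

The Betti bound is Lemma 3.1, so it remains to prove the vanishing. Let $\eta>0$ be small in terms of $\alpha$ and $\sigma$, and suppose $\gamma\le\eta d$. Put
$$e=\lfloor\eta d\rfloor,\qquad d'=d-\gamma-e,\qquad \mathbb P^s=\mathbb P(V_e),\qquad \nu=b_d-b_{d'}\le6\eta d^3.$$
Let $A:V_e\to\mathbb Ff_0\oplus GV_{d-\gamma}$ be a general linear map. On $B\times\mathbb P^s\times\mathbb A^1$ consider the family
$$\varphi(F,g,u)=GFg+uA(g).$$
Let $j:Y\hookrightarrow B\times\mathbb P^s\times\mathbb A^1$ be the open set where $\varphi$ is a nonzero multiple of an element of $\mathcal T\cap U$. The map $j$ is affine. For general $(F,u)$, the fibre of $Y$ is a general $s$-dimensional linear section of $\mathcal T\cap U$.

For a local system $W$ on $Y$, let $P(W)$ be the restriction to $\mathbb P^s_K$ of the nearby cycles of $j_!W[s]$ at $u=0$. This is an exact functor to perverse sheaves. At $u=0$ every surface in the family has $X_F$ as a component. We first factor out its contribution.

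**Proposition 4.1.** *There are perverse sheaves $\mathcal N_{ij}$ on $\mathbb P^s_K$ such that, for all $c$ and $a$, the sheaf $P(\wedge^c\mathcal V\otimes\operatorname{Sym}^a\mathcal V)$ has a finite filtration with associated graded*
$$\bigoplus_{i\le c,\ j\le a}\wedge^{c-i}H\otimes\operatorname{Sym}^{a-j}H\otimes\mathcal N_{ij}.$$

*Proof.* Let $\mathcal E$ be the constructible sheaf on $\mathbb P^s_K$ with stalks $H^2_c(X_F\setminus X_{Gg})(1)$. Its image in $H^2(X_F)(1)$ consists of the classes orthogonal to all components of $X_F\cap X_{Gg}$. Divisor classes on $X_F$ have finite Galois orbits, so by the monodromy theorem they are multiples of the hyperplane class. We obtain an exact sequence
$$0\to\mathcal E_0\to\mathcal E\to H\to0.$$

Let $\mathcal R$ be the sheaf with stalks $H^2(X_\varphi)(1)$, equipped with the intersection pairing projected away from the hyperplane class. There is a map $\mathcal E\to\mathcal R|_{u=0}$. The component $X_F$ has multiplicity one, so the induced pairing on $\mathcal E$ is pulled back from $H$. In particular $\mathcal E_0$ pairs to zero with $\mathcal E$.

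Over $Y$, the sheaf $\mathcal R$ acts on $\wedge^\bullet\mathcal V\otimes\operatorname{Sym}^\bullet\mathcal V$ by two multiplications and two contractions. Passing to nearby cycles gives four maps
$$\mathcal E\otimes\mathcal M\to\mathcal M,\qquad \mathcal M=\bigoplus_{c,a}P(\wedge^c\mathcal V\otimes\operatorname{Sym}^a\mathcal V),$$
which satisfy the Clifford and Weyl relations. Tensoring with a constructible sheaf is right exact for the perverse $t$-structure. So these maps factor through ${}^pH^0$, which is right exact in both tensor factors.

Let $\mathrm{Fil}^r\mathcal M$ be the sum of the images of all products of $x$ multiplications by $\mathcal E$ and $y$ multiplications by $\mathcal E_0$, with $x+2y\ge r$. This filtration is finite in each bidegree. Multiplication by $\mathcal E$ raises it by $1$, and multiplication by $\mathcal E_0$ raises it by $2$. Contraction by $\mathcal E$ lowers it by at most $1$, and contraction by $\mathcal E_0$ preserves it.

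The induced operators of degree $\pm1$ on $\operatorname{gr}\mathcal M$ therefore factor through $H$. So $\operatorname{gr}\mathcal M$ is a module over the Clifford–Weyl algebra of $H\oplus H^\vee$, with locally nilpotent contractions. In characteristic zero such a module is $\wedge^\bullet H\otimes\operatorname{Sym}^\bullet H\otimes\mathcal N$, where $\mathcal N$ is the joint kernel of the contractions. Let $\mathcal N_{ij}$ be its bigraded pieces. ∎

**Proposition 4.2.** *We have $\mathcal N_{ij}=0$ for $i>\nu$. For $j\le\sigma d^3$, every composition factor modulo $\ell$ of $H^*(\mathbb P^s_{\overline K},\mathcal N_{ij})$ has Fourier rank at most $C\sqrt\eta\,d^3$, where $C$ depends only on $\sigma$.*

*Proof.* Write $\mathcal V'=[\mathcal V]-[H]$. Inverting the generating series in Proposition 4.1 gives
$$[\mathcal N_{ij}]=P(\wedge^i\mathcal V'\cdot\operatorname{Sym}^j\mathcal V')$$
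in the Grothendieck group.

*Step 1: local identities modulo $\ell$.* Let $x\in\mathbb P^s_K$, and let $Y_x$ be the pullback of $Y$ to the henselization at $x$. The stalk $\mathcal E_x$ extends to a local system on $Y_x$, which maps to $\mathcal V$ compatibly with the pairings. So $H$ is a subquotient of $\mathcal V$ on $Y_x$. Hence, on $Y_x$ and modulo $\ell$, the class $\mathcal V'$ is that of an actual $\mathbb F_\ell$-representation of rank $\nu$.

The stalk of $P(W)$ at $x$, with its Galois action, depends only on $W|_{Y_x}$. It follows that an identity which holds modulo $\ell$ on every $Y_x$ holds modulo $\ell$ after applying $P$. For $i>\nu$, the stalks of $\mathcal N_{ij}$ thus have Euler characteristic zero. Since $\mathcal N_{ij}$ is perverse, it vanishes.

Put $\lambda(z)=\sum(-z)^i\wedge^i\mathcal V'$ and $\beta(z)=\lambda(z^\ell)/\lambda(z)$. Then
$$\sum_jz^j\operatorname{Sym}^j\mathcal V'=\prod_{r\ge0}\beta(z^{\ell^r}).$$
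On an $\mathbb F_\ell$-representation, the eigenvalues of any element are permuted by the $\ell$th power map. So on $Y_x$ and modulo $\ell$, the series $\beta$ is a polynomial of degree at most $\ell\nu$.

Give $\wedge^n$ weight $n$. We may now replace $\wedge^i\mathcal V'\cdot\operatorname{Sym}^j\mathcal V'$ by a polynomial $Q$ in the exterior powers of $\mathcal V$ and $H$. This polynomial is independent of $x$, and its weight is at most
$$\nu+\sum_r\min(\ell\nu,j\ell^{-r})\le\nu+6\sqrt{\nu\sigma d^3}=:\rho_0.$$

*Step 2: Euler characteristics.* Put $\kappa=2\eta d^3$. Work on the open set where the coefficient of $f_0$ in $\varphi$ is nonzero. Let $\mathcal K_{x,y,k}$ be the complex with stalks
$$R\Gamma\big(X_\varphi^x\times X_F^y\times(\operatorname{Sing}X_\varphi)^k\big),$$
extended by zero. We have $[\mathcal V]=[R\Gamma(X_\varphi)]-3$ and $[H]=[R\Gamma(X_F)]-3$. By Lemma 3.2, for general $(F,u)$ we also have $[j_!\mathbb Q_\ell]=\sum_{k\le\kappa}(-1)^k[\wedge^k\mathcal S]$. Hence $[j_!Q]$ is an integer combination of direct summands of the $\mathcal K_{x,y,k}$ with $x+y\le\rho_0$ and $k\le\kappa$.

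Fix $u$, $g$ and the $x+y+k$ points. The forms $F$ satisfying the incidence conditions make up an affine subspace of codimension at most $x+y+4k$, or the empty set. So for each $u$, the Fourier transform of $\mathcal K_{x,y,k}$ in the variable $F$ has support of dimension at most
$$\rho=s+4\rho_0+7\kappa\le C\sqrt\eta\,d^3.$$
This also holds with $\overline{\mathbb F}_\ell$-coefficients. The bound survives taking nearby cycles, restricting to a linear subspace $\mathbb P^l\subset\mathbb P^s$ defined over $\mathbb F$, and pushing forward to $B$. Therefore the Euler characteristic of $\mathcal N_{ij}$ on each such $\mathbb P^l$ is, modulo $\ell$, a combination of representations of Fourier rank at most $\rho$.

*Step 3: individual groups.* Take a general flag in $\mathbb P^s$, and induct on $l$ for the perverse sheaves $\mathcal N_{ij}|_{\mathbb P^l}[l-s]$. By weak Lefschetz and its dual, each cohomology group outside degree $0$ is a subobject or quotient of a group on $\mathbb P^{l-1}$. The Euler characteristic then gives the bound in degree $0$. ∎

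*Proof of Theorem 1.3.* Suppose $H^r(\mathcal T\cap U,W)\ne0$ for some $r\le s$. By weak Lefschetz, this group embeds as a constant subsheaf in the cohomology of the general fibres of $Y\to B\times\mathbb A^1$. Dually, their compactly supported cohomology has a constant quotient. Nearby cycles are $t$-exact and commute with proper pushforward. So $H^*(\mathbb P^s_{\overline K},P(W))$ has a trivial composition factor.

By Propositions 4.1 and 4.2, a trivial factor occurs in
$$\wedge^{c-i}H\otimes\operatorname{Sym}^{a-j}H\otimes H^*(\mathbb P^s_{\overline K},\mathcal N_{ij})$$
for some $i\le\nu$. In characteristic zero, tensor products of semisimple representations are semisimple. Since $H$ is self-dual, an irreducible summand $R$ of $\wedge^{c-i}H\otimes\operatorname{Sym}^{a-j}H$ must be a composition factor of $H^*(\mathbb P^s_{\overline K},\mathcal N_{ij})$.

By Proposition 4.2, all factors of $R$ modulo $\ell$ have Fourier rank at most $C\sqrt\eta\,d^3$. By Lemma 3.3, one of them has Fourier rank at least $\lfloor\min(\alpha/2,10^{-3})d^3\rfloor$. For small $\eta$ this is a contradiction. We may take $\epsilon=\eta^3/10$. ∎

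## 5 Error terms for short traces

We return to $\mathbb F_q$ and the parameters $\delta,t,\tau,\theta$ of Section 2. The aim is a strong tail bound for linear combinations of the $p_k$, valid on a large set of surfaces.

An irreducible curve is *low* if it is a component of a complete intersection of two surfaces of degree at most $\delta d$. Let $W$ be an irreducible surface of degree $e\le t$. Put $K_W=4h_W(\lfloor\delta d\rfloor)\ge4\tau e$. Let $\mathcal G_k(W)$ be the set of closed points of degree $k$ on $W$ that lie on no low curve. Let $\mathcal B_W$ be the event that
$$\Big|k\sum_{P\in\mathcal G_k(W)}(1_{f(P)=0}-q^{-k})\Big|\ge q^k/2\quad\text{for some }K_W<k\le2K_W.$$
For a squarefree product $g$ of equations of such surfaces, put $\mathcal B_g=\bigcap_{W\mid g}\mathcal B_W$. This event depends only on $f$ modulo $g$.

**Definition.** Put $\gamma=\lfloor\sqrt\delta\,d\rfloor$. We call $f$ *$\delta$-good*, or simply *good*, if no $\mathcal B_W$ occurs and $f\notin I_\Gamma+(x_0^\gamma)$ for every low curve $\Gamma$. In particular, a good surface contains no low curve.

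**Proposition 5.1.**

1. *If $\deg g\le2t$, then $\Pr[\mathcal B_g]\le q^{-2\tau\deg g}$.*
2. *The form $f$ is good with probability at least $1-q^{-d/C}$.*
3. *Let $w_k$ be the number of geometric components of $W$ defined over $\mathbb F_{q^k}$. If $f$ is good, then for all $k$,*
$$|\#(X_f\cap W)(\mathbb F_{q^k})-w_kq^k|\le4ed^2q^{k/2}.$$

*Proof.* (1) Every $P\in\mathcal G_k(W)$ has $h_P(\lfloor\delta d\rfloor)=K_W/4$. By Proposition 2.1, any two such points with $k\le2K_W$ are independent in degree $\lfloor d/2\rfloor$. They do not lie on $g/W=0$. So, conditionally on $f$ modulo $g/W$, the values $f(P)$ are uniform and pairwise independent. Chebyshev's inequality bounds the conditional probability of $\mathcal B_W$ by $\sum_{k>K_W}8ekq^{-k}\le q^{-K_W/2}$. Induct on the number of factors of $g$.

(2) Let $\Gamma$ be a low curve. Let $e_1$ be the least degree of a surface containing it, and $e_2\le\delta d$ the least degree of a further equation. Then
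$$e_2\deg\Gamma\ge h_\Gamma(e_2-1)\ge e_1e_2^2/6.$$
Restricting to a general plane gives $h_\Gamma(x)-h_\Gamma(x-1)\ge\deg\Gamma$ for $x\ge e_1+e_2$. So $f\in I_\Gamma+(x_0^\gamma)$ has probability at most $q^{-\gamma e_1e_2/6}$. There are at most $e_1e_2q^{7\delta de_1e_2}$ such curves. Sum over these, and sum (1) over the at most $q^{4e^3}$ surfaces of each degree $e$.

(3) Weil's bound gives the inequality with $w_k$ replaced by the corresponding number $v_k$ for the curve $X_f\cap W$. By [De] and [Ka2],
$$\#W(\mathbb F_{q^k})=w_kq^{2k}+O(d^4q^{3k/2}). \tag{5.1}$$
Let $K_W<k\le2K_W$. The points of $W$ on low curves lie on at most $q^{k/4}$ sections of $W$ of degree $\lfloor\delta d\rfloor$. Each section meets $X_f$ in at most $d^3$ points. These points, together with the points defined over proper subfields, contribute $O(d^5q^{k/2})$ to
$$\#(X_f\cap W)(\mathbb F_{q^k})-q^{-k}\#W(\mathbb F_{q^k}).$$
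Since $\mathcal B_W$ fails, $|v_k-w_k|<1$, so $v_k=w_k$ in this range. The sequence $v_k-w_k$ satisfies a linear recurrence of order at most $ed+e\leq K_W$ with nonzero roots. It therefore vanishes identically. ∎

Put
$$y_k=q^{-k}\sum_{\deg P=k}(1_{f(P)=0}-q^{-k}),\qquad N=\sum_kq^{-k}|y_k|.$$
For a real sequence $c=(c_k)$ supported on $1\le k\le K$, write $\|c\|=\sum|c_k|/k$. Sorting the points in (1.1) by degree gives, for smooth $f$ and bounded $c_k$,
$$\sum_kc_k\frac{p_k}k=\sum_kc_ky_k+\sum_{k\text{ even}}\frac{c_k}k+O(1+N). \tag{5.2}$$

**Proposition 5.2.** *For each fixed $A$ and all $x\ge0$, we have $\Pr[f\in U,\ N\ge x]\le Ce^{-Ax}$.*

*Proof.* For smooth $f$, the trivial bounds and Deligne's bound give $q^{-k}|y_k|\le\frac Ck\min(q^k,d,d^3q^{-k})$. So $N\le Cd$, and the terms with $k>k_1=\lceil3\log_qd\rceil$ contribute $O(1)$.

For $r\le d/k_1$, the values of $f$ at any $r$ closed points of degree at most $k_1$ are independent. For even $r$, Hoeffding's moment inequality then gives $\|q^{-k}y_k\|_r\le C\sqrt r\,q^{-k/2}$ for $k\le k_1$. Take the largest even $r\le\min(x,d/k_1)$. For large $x$, Markov's inequality bounds the probability by $x^{-r/3}$. This suffices if $x\le d/k_1$. Otherwise it is at most $q^{-d/48}$, which suffices because we may assume $x\le Cd$. ∎

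**Proposition 5.3.** *Let $|c_k|\le A$ and $K\le\theta d^3$, and put $\Sigma=\sum c_k^2/k$. There is a random variable $S$ with $\sum c_ky_k=S+O(1)$ for good $f$, such that $\mathbb ES^2\le2\Sigma$ and*
$$\Pr[|S|\ge x]\le C\exp(-1.2x+0.72\,\Sigma)\quad\text{for }x\le\frac{10^{-3}d}{\max(K^{1/3},\sqrt d)}.$$

*Proof.* Call a closed point of degree $k$ *general* if $k\le\sqrt d$, or if it lies on no surface of degree at most $k^{1/3}/4$. Let $S$ be the contribution of the general points.

For $k>\sqrt d$ there are at most $q^{k/16}$ excluded irreducible surfaces. Apply Proposition 5.1(3) and (5.1) to each, and Bézout's theorem to their pairwise intersections. The other points then contribute $O(q^{-k/4})$ to $y_k$.

A general point of degree $k>\sqrt d$ has $h_P(\lfloor k^{1/3}/4\rfloor)>k/384$. By Proposition 2.1 it is independent in degree $\lceil400k^{1/3}\rceil$. Hence the moments of $S$ of order at most $d/(402\max(K^{1/3},\sqrt d))$ agree with those of the sum $S^*$ in which all the indicators are independent. We have $\mathbb E(S^*)^2\le2\Sigma$ and $\mathbb Ee^{\pm1.2S^*}\le Ce^{0.72\Sigma}$. Now use $|S^*|^r\le(r/1.2e)^re^{1.2|S^*|}$, with $r$ the least even integer that is at least $1.2x$. ∎

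For larger deviations we must deal with dependent sets of points.

**Proposition 5.4.** *For each fixed $A\ge1$ there is $C$ with the following property. If $|c_k|\le A$, $T\ge C(1+\|c\|)$ and $KT\le Ad^3$, then*
$$\Pr\Big[f\text{ is smooth and good},\ \Big|\sum c_k\frac{p_k}k\Big|\ge T\Big]\le Ce^{-AT}.$$

*Proof.* After rescaling and enlarging $A$, we may assume $|c_k|\le1$. Let $f'$ be an independent copy of $f$. For a closed point $P$ of degree $k$, put
$$x_P=c_kq^{-k}(1_{f(P)=0}-1_{f'(P)=0}).$$
Let $\varepsilon_i$ be the elementary symmetric functions of the $x_P$. Put $r=\lfloor\theta T/A\rfloor$, so that $rK\le\theta d^3$. We will prove that, for every fixed $B\ge1$,
$$\mathbb E\big[1_{f,f'\text{ good}}\,|\varepsilon_r|\big]\le4(r+1)B^{-r}e^{2B^2\|c\|}. \tag{5.3}$$

*Step 1: (5.3) suffices.* Let $\eta>0$ be a small constant. By [Po] and Propositions 5.1–5.3, with probability at least $\frac14$ the form $f'$ is smooth and good, with $N(f')\le\eta T$ and $|\sum c_ky_k(f')|\le T/4$. Suppose also that $f$ is in our event and $N(f)\le\eta T$. Then (5.2) gives $|\varepsilon_1|\ge T/2$, while
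$$\sum x_P^2\le4\|c\|+N(f)+N(f')\le T/4.$$
Change signs so that $\varepsilon_1>0$. Since $|x_P|\le1$ and $r\le T/8$, Newton's identities give inductively
$$i\varepsilon_i\ge\tfrac T2\varepsilon_{i-1}-\tfrac T4\sum_{j\ge2}\varepsilon_{i-j}\ge\tfrac T4\varepsilon_{i-1},\qquad\text{and so}\qquad\varepsilon_i\ge2\varepsilon_{i-1}\quad(i\le r).$$
Thus $|\varepsilon_r|\ge1$. The proposition follows from (5.3) and Proposition 5.2, on choosing first $B$ and then $C$ large.

*Step 2: removing dense surfaces.* Fix good $f$ and $f'$. Work with polynomials in $\zeta,u$ modulo $\zeta^{r+1}$, with the submultiplicative norms $\|\sum a_{ij}\zeta^iu^j\|_\varrho=\sum|a_{ij}|B^i\varrho^j$. Put
$$\Pi_Y=\prod_{P\in Y}(1+x_P\zeta u^{\deg P}),\qquad \Pi=\Pi_{\mathbb P^3}=\sum_Zx_Z\zeta^{\#Z}u^{|Z|}.$$
Here $x_Z=\prod_{P\in Z}x_P$, and $\#Z$ is the number of closed points of $Z$. Let $\Pi^\circ$ be the part of this sum in which no surface is dense for $Z$.

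Every nonzero term has $Z\subset X_f\cup X_{f'}$ and $|Z|\le\theta d^3$. Two irreducible surfaces of degrees $e,e'\le t$ therefore share at most $2dee'$ points of $Z$. So a union of dense surfaces of total degree $n\le2t$ contains at least $\tau n-dn^2\ge\tau n/2$ points of $Z$. As $|Z|<\tau t/2$, all the dense surfaces together have degree at most $t$. Inclusion–exclusion gives
$$\Pi^\circ=\Pi\cdot\sum_{\deg g\le t}\mu(g)\,D_g\,\Pi_{X_g}^{-1}.$$
Here $\mu(g)$ is the Möbius function, and $D_g$ is the sum over those $Z\subset X_g$ for which every component of $X_g$ is dense. If $\deg g=n$, every term of $D_g$ has degree at least $\tau n/2$ in $u$.

Take $\varrho=q^{1/4}$; we may assume $B\le q^{1/8}$. For irreducible $W$ of degree $e$, expand $\log\Pi_W$. The linear terms are bounded by Proposition 5.1(3), since the main terms for $f$ and $f'$ cancel. The higher terms are bounded using $\#(X_f\cap W)(\mathbb F_{q^k})\le2edq^k$. This gives $\|\Pi_W^{\pm1}\|_\varrho\le e^{Ced^2}$.

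Let $\Delta$ be the set of points of $X_f\cup X_{f'}$ lying on two components of $X_g$. It has at most $nd^2$ points, of which at most $ed^2$ lie on $W$. The factor of each such point, and its inverse, has norm at most $2$. Once $Z\cap\Delta$ is fixed, the remaining sum in $D_g$ is a product of truncations of the $\Pi_{W\setminus\Delta}$. Hence $\|D_g\Pi_{X_g}^{-1}\|_\varrho\le e^{Cnd^2}$, and
$$\sum_{g\ne1}\|D_g\Pi_{X_g}^{-1}\|_1\le\sum_{1\le n\le t}q^{4n^3}e^{Cnd^2}q^{-\tau n/8}\le\tfrac12.$$
Set $u=1$, and let $\varepsilon_i^\circ$ be the coefficient of $\zeta^i$ in $\Pi^\circ$. We obtain
$$B^r|\varepsilon_r|\le2\sum_{i\le r}B^i|\varepsilon_i^\circ|.$$

*Step 3: removing clusters.* Consider the sets $Z$ indexing $\varepsilon_i^\circ$. By Proposition 2.2 we can fix a decomposition $Z=Z_1\sqcup Z_2$ of each, independently of $f$ and $f'$. Here $Z_1$ is a disjoint union of clusters, and $Z_2$ is independent in degree $\lfloor d/3\rfloor$.

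The union of any two sets $Z_2$ is independent in degree $d$, so distinct $x_{Z_2}$ are orthogonal. Any subsum of $\sum B^{\#Z_2}x_{Z_2}$ therefore has second moment at most
$$\prod_P(1+B^2\mathbb Ex_P^2)\le e^{4B^2\|c\|}.$$
By Cauchy–Schwarz,
$$\mathbb E\big[1_{f,f'\text{ good}}B^i|\varepsilon_i^\circ|\big]\le e^{2B^2\|c\|}\sum_{Z_1}(B/q)^{|Z_1|}\Pr[f,f'\text{ good},\ Z_1\subset X_f\cup X_{f'}]^{1/2}.$$

A cluster of size $j$ lies on one of at most $C^jq^{700\delta j}$ curves, each of degree at most $100j/d$. Such a curve carries at most $C^jq^j$ finite sets of size $j$. For good $f$ and $f'$, it meets $X_f\cup X_{f'}$ in at most $200j$ points. So there are at most $C^jq^{(1+700\delta)j}$ sets $Z_1$ of size $j$, and at most $C^jq^{700\delta j}$ of them lie in $X_f\cup X_{f'}$.

A second use of Cauchy–Schwarz bounds the last sum by $\sum_j(CBq^{-1/2+700\delta})^j\le2$. This proves (5.3). ∎

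## 6 Proof of Theorems 1.1 and 1.2

For smooth $f$ and $\Phi\in C_c^\infty(\mathbb R^2)$, define
$$\mu_f(\Phi)=\sum_{c,a\ge0}(-1)^cE_cS_a\,\Phi(c/b,a/b),\qquad \Lambda(z,w)=\frac{L_f(e^{-z/b})}{L_f(e^{-w/b})}.$$
Theorem 1.3 will show that the average of $\mu_f$ concentrates on the line $x=0$. Section 5 will bound its order along that line. Two formal identities then determine it.

**Lemma 6.1.** *Let $h\ge1$, $K=b/h$ and $\operatorname{Re}z_0,\operatorname{Re}w_0\ge0$. There are $16$ real sequences, independent of $f$ and supported on $k\le K$, with*
$$c_k=\operatorname{Re}(e^{-kw_0/b}-e^{-kz_0/b})+O(k/K)\qquad(k\le K),$$
*such that*
$$\log|\Lambda(z,w)|\le Ch+\max_c\sum_kc_k\frac{p_k}k$$
*whenever $|z-z_0-h|\le h/2$ and $|w-w_0-h|\le h/2$. The constants are absolute.*

*Proof.* The case $h>b$ is trivial. For an eigenvalue $\zeta$, let $g(z)=\log(1-\zeta e^{-z/b})$, and let $\vartheta\in[-\pi,\pi]$ be the argument of $\zeta e^{-z_0/b}$. Put $z_1=z_0+h$ and $\omega=(1+K|\vartheta|)^{-2}$. On the given disc $|g''|\le C\omega/h^2$, so
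$$g(z)=g(z_1)+(z-z_1)g'(z_1)+O(\omega).$$
Expand $g(z_1)$ and $hg'(z_1)$ in powers of $\zeta$. Insert a smooth cutoff that equals $1$ for $k\le K/2$ and vanishes for $k\ge K$. By Poisson summation this changes each of them by $O(\omega)$.

The function $\omega$ is majorized by a trigonometric polynomial of degree at most $K$ with coefficients $O(1/K)$, namely a multiple of the sum of two shifted Fejér kernels. Treat $w$ in the same way, and sum over the $b$ eigenvalues. The resulting bound is affine in the four real coordinates of $(z-z_1)/h$ and $(w-w_0-h)/h$. It is therefore at most its maximum over the $16$ corners of a cube. ∎

**Proposition 6.2.** *Fix $\delta\le\delta_0$ and $\sigma\ge1$. There are $C$ and $D$ such that the following hold whenever $\Phi$ is supported in $[-\sigma,\sigma]^2$ and $\|\Phi\|_{C^{D+3}}\le1$. Let $\mathbf 1$ be the indicator of the smooth $\delta$-good forms.*

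1. *$\mathbb E\big[\mathbf 1\,|\mu_f(\Phi)|^{3/2}\big]\le C$.*
2. *$\mathbb E\big[\mathbf 1\,|\mu_f(e^{-Rx}\Phi)|\big]\le CR^{3/2}$ for $R\ge C$.*

*Proof.* All probabilities below are of events intersected with $\{\mathbf 1=1\}$. Put $\widehat\Phi(z,w)=\iint\Phi(x,y)e^{zx+wy}\,dx\,dy$. For $R\ge0$, Fourier inversion gives
$$\mu_f(e^{-Rx}\Phi)=\frac1{(2\pi i)^2}\iint_{\operatorname{Re}z=\operatorname{Re}w=1}\widehat\Phi(z,w)\,\Lambda(z+R,w)\,dz\,dw.$$
Choose $\kappa>0$ small in terms of $\sigma$, then $D$ large, and let $T$ exceed a large constant. For $s\in\mathbb R^2$, put
$$\langle s\rangle=(1+|s|^2)^{1/2},\qquad T(s)=T+D\log\langle s\rangle,\qquad h(s)=\kappa T(s).$$
Move the contour to $(z,w)=(h(s)+is_1,\ h(s)+is_2)$. There $|\widehat\Phi|\le Ce^{0.01T(s)}\langle s\rangle^{-D-3}$. So if $\log|\Lambda(z+R,w)|\le0.99\,T(s)$ on the whole contour, then $|\mu_f(e^{-Rx}\Phi)|\le Ce^T$.

For each $s\in\mathbb Z^2$, apply Lemma 6.1 with $h=h(s)$, $z_0=R+is_1$ and $w_0=is_2$. These discs cover the contour. Thus $|\mu_f(e^{-Rx}\Phi)|>Ce^T$ forces
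$$\sum_kc_k\frac{p_k}k\ge0.97\,T(s) \tag{6.1}$$
for some $s\in\mathbb Z^2$ and one of its $16$ sequences. These sequences satisfy $KT(s)=b/\kappa$ and $\|c\|\le C\log(2+R+|s|)$, with $C$ absolute.

Since $D$ is large, Proposition 5.4 applies as soon as $T(s)\ge C_1\log(2+R)$, for a suitable constant $C_1$. It bounds the probability of (6.1) by $Ce^{-2T(s)}$. For $R=0$ this covers every $s$, and summing over $s$ proves (1).

For (2), let $R$ be large and $T\ge\log R$. It remains to treat those $s$ with $T(s)<C_1\log(2+R)$. Split the sum (6.1) at $K_1=b/(\log R)^4$. The upper part has $\|c\|\le C\log\log R$. By Proposition 5.4, it exceeds $0.01\,T(s)$ with probability at most $Ce^{-2T(s)}$. By Proposition 5.2, the same is true of the error term in (5.2).

In the lower part, $c_k=1-e^{-kR/b}+O(\min(1,k|s|/b)+k/K)$. Hence, with absolute constants,
$$\sum\frac{c_k^2}k\le\log R+C\log(2+|s|),\qquad \sum_{k\text{ even}}\frac{c_k}k\le\tfrac12\log R+C\log(2+|s|).$$
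Proposition 5.3 applies to deviations up to $10^{-3}(\log R)^{4/3}$, which is enough. It bounds the remaining probability by $CR^{1.32}\langle s\rangle^{C_2}e^{-1.1T(s)}$, with $C_2$ absolute. Summing over $s$ gives
$$\Pr\big[|\mu_f(e^{-Rx}\Phi)|>Ce^T\big]\le CR^{1.32}e^{-1.1T}\qquad(T\ge\log R).$$
Integrating this tail proves (2). ∎

Let $\Omega_\delta$ be the set of smooth $\delta$-good $f$ for which $f|_{x_0=0}$ is also smooth. By [Po] and Proposition 5.1, it has probability $1-O(1/q)$.

**Proposition 6.3.** *Suppose $\Phi$ is supported in $\{x>0\}$. If $\delta$ is small enough and $q$ is large enough, then $\mathbb E[1_{\Omega_\delta}\mu_f(\Phi)]\to0$ as $d\to\infty$.*

*Proof.* The terms of $\mu_f(\Phi)$ have $c\ge\alpha d^3$ and $a\le\sigma d^3$ for some $\alpha,\sigma>0$. Take $\epsilon$ from Theorem 1.3, and choose $\delta$ so that $\gamma+t\le\epsilon d$.

Apart from smoothness of $X_f$ and the events $\mathcal B_W$, membership in $\Omega_\delta$ depends only on $f$ modulo $x_0^\gamma$. We replace $\prod_W(1-1_{\mathcal B_W})$ by the truncated sieve
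$$\sum_{\deg g\le t}\mu(g)1_{\mathcal B_g}.$$
If some $\mathcal B_W$ occurs, pair each $g$ prime to $W$ with $gW$. This shows that the error is at most $\sum_{t<\deg g\le2t}1_{\mathcal B_g}$. By Proposition 5.1(1), the error has mean at most $q^{-\tau t}$. As $|E_cS_a|\le C^{d^3}$, it is negligible for large $q$.

Each remaining term is a sum over admissible cosets modulo $x_0^\gamma g$. By (1.2), their total contribution is at most
$$C^{d^3}q^{-\epsilon d^3/2}\sum_{\deg g\le t}\Pr[\mathcal B_g]\le2C^{d^3}q^{-\epsilon d^3/2}.\qquad∎$$

*Proof of Theorem 1.2.* Take any sequence of odd $q\to\infty$, and for each $q$ any sequence of $d\to\infty$. Let $\operatorname{Lim}$ be the iterated limit, first in $d$ and then in $q$, along nonprincipal ultrafilters. It suffices to compute $\operatorname{Lim}$ of the average of $D_\phi$. By Proposition 6.2(1),
$$\mu_\infty(\Phi)=\operatorname{Lim}\mathbb E[1_{\Omega_{\delta_0}}\mu_f(\Phi)]$$
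defines a distribution supported in $[0,1]\times[0,\infty)$. By the same bound and Hölder's inequality, it is unchanged if $\delta_0$ is replaced by any smaller $\delta$.

Proposition 6.3 now shows that $\mu_\infty$ is supported on $x=0$. So locally it is a finite sum
$$\mu_\infty(\Phi)=\sum_j\mu_j\big(\partial_x^j\Phi(0,\cdot)\big),$$
where the $\mu_j$ are distributions supported in $y\ge0$. Thus $\mu_\infty(e^{-Rx}\Phi)$ is a polynomial in $R$. Proposition 6.2(2) forces $\mu_j=0$ for $j\ge2$.

Let $\psi\in C_c^\infty(\mathbb R)$ satisfy $\psi(-1)=0$. We suppress a cutoff in $x$ that equals $1$ near $[0,1]$. The identity $L_f(v)/L_f(v)=1$ gives $\mu_f(\psi(x+y))=\psi(0)$. The functional equation $L_f(1/v)/L_f(v)=\pm v^{-b}$ gives $\mu_f(\psi(y-x))=0$. Therefore
$$\mu_0(\psi)+\mu_1(\psi')=\psi(0),\qquad \mu_0(\psi)-\mu_1(\psi')=0.$$
Hence $\mu_1(\psi')=\frac12\psi(0)$. It follows that $\mu_1(\chi)=-\frac12\int_0^\infty\chi$ for every test function $\chi$.

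By Poisson summation and the identity $\sum_{k\ge1}p_ku^k=-uL_f'(u)/L_f(u)$,
$$D_\phi(f)=\hat\phi(0)+\frac2b\sum_{k\ge1}\hat\phi(k/b)p_k=\hat\phi(0)-2\mu_f\big(x\,\hat\phi(x+y)\big).$$
The limiting average over $\Omega_{\delta_0}$ is thus $\hat\phi(0)+\int_0^\infty\hat\phi=\hat\phi(0)+\frac12\phi(0)$.

It remains to consider the other smooth forms. Those that are not good contribute $O(bq^{-d/C})$, because $|D_\phi|\le Cb$. The good ones outside $\Omega_{\delta_0}$ contribute $O(q^{-1/3})$, by Proposition 6.2(1) and Hölder's inequality. ∎

*Proof of Theorem 1.1.* In this proof, averages and probabilities are taken over $U(\mathbb F_q)$. Apply (1.2) with $G=x_0$, $c=b$ and $a=0$. The admissible cosets cover all but a proportion $O(1/q)$ of $U(\mathbb F_q)$. So for large $q$ and $d$, the sign $(-1)^{m(f)}$ has average $O(1/q)$. That is, $m(f)$ is odd with probability $\frac12+O(1/q)$.

Choose $\phi\ge0$ as in Theorem 1.2, with $\phi(0)=1$ and $\hat\phi(0)\le\epsilon/2$. Then $m(f)\le D_\phi(f)$. So for large $q$ and $d$, the average of $m(f)$ is at most $\frac12+\epsilon$. Consequently
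$$\Pr[m\ge2]\le\tfrac12\,\mathbb E\big[m-1_{m\text{ odd}}\big]\le\tfrac\epsilon2+O(1/q).$$
Each parity has probability $\frac12+O(1/q)$. So for large $q$, each of $m=0$ and $m=1$ has probability at least $\frac12-\epsilon$. ∎
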